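# Furstenberg measures of $\mathrm{SL}_d(\mathbb R)$ have the Lyapunov dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finitely supported Zariski dense random walk on $\mathrm{SL}_d(\mathbb R)$, we compute the dimension and the Furstenberg entropy of the stationary measure on each partial flag variety. They depend only on the random walk entropy and the Lyapunov exponents. No separation, discreteness or Diophantine condition is assumed.

## 1. Introduction

Throughout, $\mu$ is a finitely supported probability measure on $G=\mathrm{SL}_d(\mathbb R)$, $d\ge2$, whose support generates a Zariski dense subgroup. Its Lyapunov exponents are $\lambda_1>\dots>\lambda_d$, and its random walk entropy is $h_\mu=\lim H(\mu^{*t})/t$.

For nonempty $\Theta\subset\{1,\dots,d-1\}$, let $\mathcal F_\Theta$ be the variety of flags with dimensions in $\Theta$, and let $\nu_\Theta$ be its unique $\mu$-stationary measure. List the numbers $\lambda_i-\lambda_j$ for which $[i,j)$ meets $\Theta$ as $\kappa_1\le\dots\le\kappa_D$. Here $D=\dim\mathcal F_\Theta$.

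**Theorem 1.** *The Furstenberg entropy of $\nu_\Theta$ is $\min\{h_\mu,\kappa_1+\dots+\kappa_D\}$. If $h_\mu\ge\kappa_1+\dots+\kappa_D$, then $\dim\nu_\Theta=D$. Otherwise*
$$\dim\nu_\Theta=m+\frac{h_\mu-(\kappa_1+\dots+\kappa_m)}{\kappa_{m+1}},$$
*where $m$ is the largest integer with $\kappa_1+\dots+\kappa_m\le h_\mu$.*

We note three consequences.

* For $d=2$, $\dim\nu=\min\{1,h_\mu/2\lambda_1\}$ always holds. This is the exact overlaps conjecture for $\mathrm{SL}_2(\mathbb R)$.
* If $\operatorname{supp}\mu$ freely generates a semigroup, then $h_\mu=H(\mu)$. The measure on $\mathrm P(\mathbb R^d)$ then has the Lyapunov dimension defined by Rapaport [Ra1], who predicted this under exponential separation.
* By the entropy criterion [KV], $(\mathcal F_\Theta,\nu_\Theta)$ is the Poisson boundary of $\mu$ if and only if $h_\mu\le\kappa_1+\dots+\kappa_D$.

Zariski density cannot simply be replaced by strong irreducibility and proximality: for walks on $\mathrm{SO}(2,1)$ the measure lies on a conic.

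### Previous results

Exact dimensionality is due to Hochman–Solomyak [HS] for $d=2$, to Rapaport [Ra1] for projective spaces, and to Ledrappier–Lessa [LL] for all $\mathcal F_\Theta$. The last two papers express the dimension through conditional entropies, which they do not compute, and deduce the upper bound.

For $d=2$, the formula was proved in [HS] under a Diophantine condition, and that paper asks whether the condition is needed. Rapaport–Ren [RR] treat $\mathrm{SL}_2(\mathbb C)$ under a weak Diophantine condition. Li–Pan–Xu [LPX] express the dimension on $\mathrm P(\mathbb R^3)$ through the Furstenberg entropy, under exponential separation.

For self-affine measures, after the planar results [BHR, HR], Li–Pan–Zhang [LPZ] expressed the dimension through the Furstenberg entropy in all dimensions. Their method does not determine that entropy when there are overlaps.

Separation assumptions were recently removed for self-similar measures on the line by OpenAI [O] and Kittle–Kogler [KK], and for diagonal self-affine sets by Rapaport [Ra2]. As explained in [KK], the method extends to similarities with virtually solvable rotation group, but relies on commutativity.

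To my knowledge, Theorem 1 is new already for $d=2$, and for $d\ge3$ it is new even under exponential separation.

### Method

We compute all the conditional entropies of [LL] (Theorem 2). Suppose one of them is smaller than its geometric upper bound.

1. We reduce to a quotient *group* of the unipotent group (§4). This generalises the observation in [HR] that a point determines its flag when the dimension is not full.
2. In that quotient, small perturbations of the walk act as central translations, as in the exponential drift of [BQ2]. An entropy growth theorem modelled on [Ho] then shows that the walk has no entropy at exponentially small scales (§§5–6).
3. We show that it then has no entropy at any smaller scale (§7). As in [O, KK], contributions of many blocks of the walk are collected at one scale. In place of commutativity, we use the random conjugation between blocks to prevent cancellation.

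## 2. Setting

### Roots

Let $K=\mathrm{SO}(d)$, let $A$ be the positive diagonal subgroup, and let $N$ be the lower triangular unipotent subgroup, so that $G=NAK$.

Put $\Phi=\{(i,j):1\le i<j\le d\}$. We order these roots by inclusion of intervals and use the commutative partial addition $(i,j)+(j,l)=(i,l)$. For $\alpha=(i,j)$, let $u_\alpha$ be the entry of a matrix $u$ in row $j$ and column $i$. Put
$$\alpha(a)=\log(a_{ii}/a_{jj}),\qquad \chi_\alpha=\lambda_i-\lambda_j,\qquad \chi(S)=\sum_{\alpha\in S}\chi_\alpha .$$
Thus $(aua^{-1})_\alpha=e^{-\alpha(a)}u_\alpha$. Let $\chi_-$ and $\chi_+$ be the smallest and largest $\chi_\alpha$.

A set $S\subset\Phi$ is *admissible* if $S^c$ is closed under addition. Then $U_S=\{u\in N:u_\alpha=0\text{ for }\alpha\in S\}$ is a subgroup. Solving entry by entry, each $u\in N$ factors uniquely as $u=\pi_S(u)u'$, where $u'\in U_S$ and $\pi_S(u)_\alpha=0$ for $\alpha\notin S$. The map $\pi_S$ is polynomial and commutes with conjugation by $A$.

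A *lower set* is a set closed downwards in the order. It is admissible, and its $U_S$ is normal in $N$.

### The random walk

Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $B_t=g_1\cdots g_t$. Let $\nu$ be the stationary measure on the full flag variety $\mathcal F$, and let $\xi_*$ be the standard flag. For $k_0\in K$ write $k_0B_t=n_ta_tk_t$.

We use the following standard facts; see [BQ1, Chapters 10, 13, 14] and [Gu]. They also hold for the transposed and inverse walks.

**(F1)** There is a flag $\xi=\xi(g_1,g_2,\dots)$ of law $\nu$ such that $\xi=B_t\xi_t$, where $\xi_t=\xi(g_{t+1},g_{t+2},\dots)$.

**(F2)** For each $k_0$, $t^{-1}\log a_t\to\lambda=(\lambda_i)$ in $L^1$, and $(\log a_t-t\lambda)/\sqrt t$ converges in law to a nondegenerate Gaussian on the trace-zero space. In particular, for $\alpha\ne\beta$ and $R>0$,
$$\sup_x\mathbb P(|(\alpha-\beta)(a_t)-x|\le R)\to0 .$$

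**(F3)** In each irreducible representation $V$ of $G$, uniformly over unit $v\in V$ and $\varphi\in V^*$,
$$\mathbb P(|\varphi(B_tv)|\le e^{-Ct})\le Ce^{-ct}.$$
The stationary measure on $\mathrm P(V)$ gives mass at most $C\varepsilon^c$ to the $\varepsilon$-neighbourhood of any hyperplane.

Call $P$ a polynomial on $\mathcal F$ if $k\mapsto P(k\xi_*)$ is a polynomial on $K$. Write $P$ in terms of the orthogonal projections onto the subspaces of the flag, and homogenise in Plücker coordinates. This represents all polynomials of bounded degree as $\varphi(kv)$, with $v$ a highest weight vector in one irreducible representation. So (F3) gives, for bounded degree and $P\neq0$,
$$\nu\{|P|\le\varepsilon\|P\|_\infty\}\le C\varepsilon^c. \tag{1}$$

Let $Y$ be the inverse of the chart $N\to\mathcal F$, $n\mapsto n\xi_*$. The entries of $Y(g\xi_*)$ are minors of $g$ divided by leading principal minors. By (1), $\mathbb E\log\|Y(g\xi)\|$ is bounded for $g$ in compact sets.

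The sequence $k_t$ is a Markov chain on $K$. Fix an ergodic stationary measure $\rho$ for it, and take $k_0\sim\rho$ independent of $(g_i)$. Put $\mathcal A_t=\sigma(k_0,g_1,\dots,g_t)$, $y_t=Y(k_t\xi_t)$ and $y=y_0$. Then
$$y=n_ta_ty_ta_t^{-1}. \tag{2}$$

For admissible $S$ put $x_S=yU_S$, and define the mutual information
$$h(S)=I(g_1;x_S\mid k_0).$$
These are the entropies of [LL], written in coordinates. They increase with $S$. By (2) and the chain rule,
$$I(g_{j+1},\dots,g_{j'};x_S\mid\mathcal A_j)=(j'-j)h(S). \tag{3}$$
Since $x_S$ depends on $g_1,\dots,g_t$ only through $B_t$, this gives $h(S)\le h_\mu$.

**Theorem 2.** *For every admissible $S$, $h(S)=\min\{h_\mu,\chi(S)\}$.*

### Cells

A *scale* is a function $s:\Phi\to\mathbb R$ with $s_{\alpha+\beta}\le s_\alpha+s_\beta$. Examples are $\chi$, $s(a)=(\alpha(a))_\alpha$, and $1_S$ for admissible $S$. Put
$$|u|_s=\max_\alpha|u_\alpha|e^{s_\alpha},\qquad Q_s=\{u\in N:|u|_s\le1\}.$$
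The numbers $|uv|_s$, $|u^{-1}|_s$ and $|\pi_S(u)|_s$ are bounded by polynomials in $|u|_s,|v|_s$ that do not depend on $s$.

Choose a maximal disjoint family of sets $xQ_s$, and a Borel partition of $N$ into cells lying between $xQ_s$ and $xQ_sQ_s^{-1}$. Write $[x]_s$ for the cell containing $x$.

**Lemma 3.** *If $x,x'$ are random elements of $N$ and $x'$ is $\mathcal G$-measurable, then*
$$H([x]_{s'}\mid\mathcal G)\le\sum_\alpha(s'_\alpha-s_\alpha)^++C\bigl(1+\mathbb E\log^+|x'^{-1}x|_s\bigr).$$

*Proof.* Haar measure is Lebesgue measure in the entries. Comparing volumes at the scale $\max(s,s')$ shows that, for $R\geq1$, the set $x'\{|u|_s\le R\}$ meets at most $CR^C\exp\sum(s'_\alpha-s_\alpha)^+$ cells of scale $s'$. Apply this after revealing the integer part of $\log^+|x'^{-1}x|_s$. ∎

We say that $X$ *determines $X'$ up to $e$* if $H(X'\mid X)\le e$. They are *equivalent up to $e$* if this holds in both directions. We use three consequences of the lemma routinely.

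* If $\mathbb E\log^+|x'^{-1}x|_s$ is bounded, then $[x]_s$ and $[x']_s$ are equivalent up to $O(1)$.
* **Change of variables.** Suppose $x=na\tilde xa^{-1}$ with $n,a$ measurable for $\mathcal G$. Given $\mathcal G$, the cells $[x]_s$ and $[\tilde x]_{\tilde s}$ are equivalent up to $C(1+\mathbb E\|s-s(a)-\tilde s\|)$.
* Suppose $s=O(t)$ and $\mathbb E\log\|x\|$ is bounded. An event of probability $\varepsilon$ contributes at most $C\varepsilon t+C$ to $H([x]_s\mid\mathcal G)$. So this entropy is $o(t)$ whenever $\log^+|x'^{-1}x|_s=o(t)$ in probability for some $\mathcal G$-measurable $x'$.

On $G$ fix a left-invariant Riemannian metric. For $L\ge0$, let $\langle g\rangle_L$ be the cell of $g$ in a partition whose cells have diameter at most $e^{-L}$ and contain open balls of radius $e^{-L}/4$.

## 3. The entropy of cells

The following is an entropy version of the Ledrappier–Young formulas of [Ra1, LL].

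**Proposition 4.** *Let $T$ be admissible and let $s\ge0$ be a scale. Put $S_\tau=\{\alpha:s_\alpha>\tau\chi_\alpha\}$, which is admissible. Then*
$$\lim_{t\to\infty}\frac1tH([y]_{ts}\mid k_0,x_T)=f_T(s):=\int_0^\infty\bigl(h(T\cup S_\tau)-h(T)\bigr)\,d\tau .$$

We write $f=f_\emptyset$.

*Proof.* Put $X=[y]_{ts}$. For $\tau\ge0$ put $j=\lfloor\tau t\rfloor$.

*Upper bound.* From $\mathcal A_j$ and $x_{S_\tau}$ we know $y'=n_ja_j\pi_{S_\tau}(y_j)a_j^{-1}$. We have $y'^{-1}y=a_jua_j^{-1}$, where $u\in U_{S_\tau}$ has bounded logarithmic moment. Since $s_\alpha\le\tau\chi_\alpha$ off $S_\tau$, Lemma 3 and (F2) give
$$H(X\mid\mathcal A_j,x_{S_\tau})=o(t).$$
Choose $0=\tau_0<\dots<\tau_n$ so that $S_\tau$ is constant on each $[\tau_i,\tau_{i+1})$ and $S_{\tau_n}=\emptyset$. With $j_i=\lfloor\tau_it\rfloor$,
$$H(X\mid k_0,x_T)=\sum_{i<n}I(g_{j_i+1},\dots,g_{j_{i+1}};X\mid\mathcal A_{j_i},x_T)+o(t).$$
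Up to $o(t)$, the $i$-th term is at most the same expression with $x_{S_{\tau_i}}$ in place of $X$. By (3) that expression equals $(j_{i+1}-j_i)(h(T\cup S_{\tau_i})-h(T))$.

*Lower bound.* From $X$ and $\mathcal A_j$ we know a point $\hat y=y_ju$ with $|u|_{ts-s(a_j)}\le C$. Then $\pi_{S_\tau}(u)\to1$ in probability, and hence $\pi_{S_\tau}(\hat y)-\pi_{S_\tau}(y_j)\to0$ in probability. Mutual information is lower semicontinuous under convergence in law, so
$$I(g_{j+1};X,x_T\mid\mathcal A_j)\ge I\bigl(g_{j+1};k_j,\pi_{S_\tau}(\hat y),\pi_T(y_j)\bigr)\ge h(T\cup S_\tau)-o(1).$$
Finally,
$$H(X\mid k_0,x_T)\ge\sum_j\bigl(I(g_{j+1};X,x_T\mid\mathcal A_j)-h(T)\bigr).$$
The terms are nonnegative, and Fatou's lemma finishes the proof. ∎

We deduce that $h(S)\le\chi(S)$. Take $s=1+R1_S$ and $s'=s+\varepsilon\chi1_S$, with $R$ large and $\varepsilon$ small. Both are scales, and $f(s')-f(s)=\varepsilon h(S)$. By Lemma 3 this difference is at most $\varepsilon\chi(S)$.

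**Theorem 2 implies Theorem 1.** Let $S$ consist of the roots $(i,j)$ for which $[i,j)$ meets $\Theta$. Then $N/U_S$ is the open cell of $\mathcal F_\Theta$, and $x_S$ is the image of $k_0\xi$. So $h(S)$ is the Furstenberg entropy of $\nu_\Theta$.

On compact subsets of $N$, the condition $|y^{-1}y'|_{t1_S}=O(1)$ is equivalent to the images of $y,y'$ being $O(e^{-t})$ apart. As $K$ acts isometrically, the entropy dimension of $\nu_\Theta$ is
$$f(1_S)=\int_0^\infty\min\Bigl\{h_\mu,\sum_{\kappa_i<1/\tau}\kappa_i\Bigr\}\,d\tau .$$
This is the value in Theorem 1. Since $\nu_\Theta$ is exact dimensional [LL], its dimension equals its entropy dimension [Y]. ∎

## 4. Reduction to lower sets

Call an admissible set *deficient* if $h(S)<\chi(S)$. We must show that deficient sets have entropy $h_\mu$. Assume that some exist, and let $h_*$ be the least value of $h$ on them.

**Proposition 5.** *Some deficient lower set has entropy $h_*$.*

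*Proof.* Choose $S$ maximal among admissible sets with $h(S)=h_*<\chi(S)$. Then
$$h(S')=\min\{h_*,\chi(S')\}\quad\text{for all admissible }S'\subset S. \tag{4}$$
Let $S_0$ be the largest lower subset of $S$. If $\chi(S_0)>h_*$ we are done. Assume $\chi(S_0)\le h_*$. We will find a subspace along which $y$ has full entropy, and then enlarge it beyond what (4) allows.

**Step 1: a family of scales.** Take $\sigma_0\in S\setminus S_0$ with $\chi_{\sigma_0}$ least. Some root below $\sigma_0$ lies outside $S$. So $\sigma_0=\alpha+\beta$ with $\alpha$ simple and $\beta\notin S_0$. Minimality gives $\beta\notin S$, and therefore $\alpha\in S$.

Let $J$ be the set of roots of $S$ in the additive closure of $S^c\cup\{\alpha\}$. Then $T=S\setminus J$ is admissible. The group $U_S$ acts by $\mathrm{Ad}$ on
$$\operatorname{Lie}U_T/\operatorname{Lie}U_S=\mathbb R^J,$$
and the basis vector $e_\alpha$ generates this module. The set $J$ contains $\sigma_0$, and all its roots other than $\alpha$ lie strictly above $\alpha$.

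For $R\ge1$ put $\tau_\sigma=R/\chi_\sigma$ on $T$ and $\tau_\sigma=1/\chi_\sigma$ on $J$. Put
$$\tau_*=\max\Bigl\{\min_{\sigma\in I}\tau_\sigma:\ I\subset S,\ \chi(I)>h_*\Bigr\}.$$
At $R=1$ we have $\tau_*<\tau_\alpha$, because $\{\sigma\in S:\chi_\sigma\le\chi_\alpha\}\subset S_0$. For large $R$ we have $\tau_*\ge\min_J\tau_\sigma$. By continuity we can fix $R$ with
$$\min_J\tau_\sigma\le\tau_*<\tau_\alpha .$$
Then $J_1=\{\sigma\in J:\tau_\sigma>\tau_*\}$ contains $\alpha$ and differs from $J$. So $W=\mathbb R^{J_1}$ is not $U_S$-invariant.

Fix a small $\varepsilon>0$. For $I\subset J$ define the scale
$$s^I=R1_T+1_J-\varepsilon1_I+\varepsilon1_{S^c}.$$
The roots of $S^c$ affect the integral for $f(s^I)$ only at small $\tau$, where $S_\tau\supset S$. By (4), therefore,
$$f(s^I)=\text{const}-\varepsilon|I|-\int_0^\infty(\chi(S_\tau\cap S)-h_*)^+\,d\tau,$$
where $S_\tau$ is computed for $s^I$. For $I=\emptyset$ the integrand is positive exactly when $\tau<\tau_*$. It follows that
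$$f(s^\emptyset)-f(s^I)\ \begin{cases}=\varepsilon|I|&\text{if }I\subset J_1,\\<\varepsilon|I|&\text{otherwise.}\end{cases} \tag{5}$$
The same description of small $\tau$ gives
$$f(s^J)-f(s^J1_S)=f_S(s^J). \tag{6}$$

**Step 2: an invariant subspace.** Let $\omega=(k_0,g_1,g_2,\dots)$, and let $\omega_t=(k_t,g_{t+1},\dots)$ be its shift. Resample $y'$ from the conditional law of $y$ given $(k_0,x_S)$, and put $v=y^{-1}y'\in U_S$. Let $E(\omega)$ be the smallest subspace containing $W$ and almost all the $\mathrm{Ad}(v)W$.

Conditioning further on the discrete variable $g_1$ gives an absolutely continuous conditional law. By (2), $\mathrm{Ad}(a_1)E(\omega_1)\subset E(\omega)$. Stationarity forces equal dimensions, so
$$E(\omega_t)=\mathrm{Ad}(a_t^{-1})E(\omega).$$

The pattern of zeros in the reduced echelon basis of $E(\omega)$ is thus constant, by ergodicity. A nonzero entry other than a pivot would have tight logarithm along the orbit. But it is multiplied by $e^{(\sigma-\sigma')(a_t)}$ for some roots $\sigma\ne\sigma'$, contradicting (F2). Hence $E(\omega)=\mathbb R^{J_2}$ for a fixed $J_2\supset J_1$.

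Suppose $J_2=J_1$. The stabiliser of $W$ in $U_S$ is a proper algebraic subgroup normalised by $A$, so it is $U_{S'}$ for an admissible $S'\supsetneq S$. We would have $yU_{S'}=y'U_{S'}$ almost surely. Then $x_{S'}$ is a function of $(k_0,x_S)$, and $h(S')=h(S)$. This contradicts maximality. So $J_2\supsetneq J_1$.

**Step 3: several samples.** Let $y^0,\dots,y^r$ be copies of $y$ that are conditionally independent given $(k_0,x_S)$. Put $C_i=[y^i]_{ts^J}$ and $\mathcal G_0=\sigma(k_0,C_0,\dots,C_r)$.

Since $v_i=(y^0)^{-1}y^i\in U_S$, the cell $C_0$ determines $[y^i]_{ts^J1_S}$ up to $O(1)$. By Proposition 4 and (6),
$$I(y^0;\mathcal G_0\mid k_0,C_0)\le\sum_{i\ge1}\bigl(H(C_i\mid k_0,C_0)-H(C_i\mid k_0,x_S)\bigr)=o(t). \tag{7}$$
By symmetry the same holds for every index.

Resample the whole tuple given $\mathcal G_0$, obtaining $(\hat y^i)$. Let $\mathcal G$ be generated by $\mathcal G_0$ and this new tuple. The joint law of the elements $\hat v_i=(\hat y^0)^{-1}\hat y^i$ does not depend on $t$.

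Put $u^i=(\hat y^i)^{-1}y^i$, and let $z^i\in\mathbb R^J$ be $e^{(1-\varepsilon)t}$ times the $J$-entries of $u^i$. If $|u|_{ts^J},|u'|_{ts^J}\le C$, then
$$(u^{-1}u')_\sigma=u'_\sigma-u_\sigma+O(e^{-t})\qquad(\sigma\in J).$$
So, given $\mathcal G$, the cell $[y^i]_{ts^I}$ is equivalent up to $O(1)$ to $z^i\bmod\mathbb R^I$ at resolution $e^{-\varepsilon t}$.

From $u^i=\hat v_i^{-1}u^0v_i$ we get $v_i=\hat v_i+O(e^{-\varepsilon t})$. Split $u^0-1$ into its parts on $S^c$, $J$ and $T$. The identity together with the $S^c$-part contributes an element of $U_S$ to $u^i$. The $T$-part is $O(e^{-t})$. Hence
$$z^i=\mathrm{Ad}(\hat v_i^{-1})z^0+O(e^{-\varepsilon t}), \tag{8}$$
with constants depending only on $\hat v_i$.

**Step 4: the contradiction.** For a $\mathcal G$-measurable subspace $V\subset\mathbb R^J$ put
$$\operatorname{def}(V)=\varepsilon t\dim V-H(z^0\mid z^0\bmod V).$$
Here both variables are taken at resolution $e^{-\varepsilon t}$, and entropy is computed for the conditional law given $\mathcal G$. Then $-C\le\operatorname{def}(V)\le\varepsilon t|J|$. Submodularity of entropy, together with $\operatorname{def}(V\cap V')\ge-C$, gives
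$$\operatorname{def}(V+V')\le\operatorname{def}(V)+\operatorname{def}(V')+C(V,V').$$

Put $W_i=\mathrm{Ad}(\hat v_i)W$. By (5), (7) and (8), $\mathbb E|\operatorname{def}(W_i)|=o(t)$. By Step 2, $\sum_iW_i=\mathbb R^{J_2}$ outside an event of probability $\eta_r$, where $\eta_r\to0$. The constants above are tight as $t\to\infty$, so
$$\mathbb E\operatorname{def}(\mathbb R^{J_2})\le\eta_r\varepsilon|J|t+o(t).$$
But conditioning decreases entropy, so (5) gives $\mathbb E\operatorname{def}(\mathbb R^{J_2})\ge ct-o(t)$, with $c>0$ independent of $r$. For large $r$ this is a contradiction. ∎

## 5. Entropy growth under central convolution

Let $S$ be a nonempty lower set, and let $S_{\max}$ be its set of maximal roots. Call $S$ *unsaturated* if
$$\delta:=\min_{\beta\in S_{\max}}\bigl(h(S\setminus\{\beta\})+\chi_\beta\bigr)-h(S)>0 .$$

In §§5–6 we fix an unsaturated $S$ and put $h=h(S)$. We work in the group $N/U_S$, with coordinates $(u_\alpha)_{\alpha\in S}$ and cells defined as before. For a number $t$, write $|u|_t$ and $[x]_t$ for the scale $t\chi$. The elements supported on $S_{\max}$ form a central subgroup $Z\cong\mathbb R^{S_{\max}}$.

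Write $\mathrm{err}_m(k)$ for any nonnegative function with $\int\mathrm{err}_m\,d\rho=o(m)$. For every lower set,
$$|H([y]_m\mid k_0=k)-mh(S)|\le\mathrm{err}_m(k). \tag{9}$$
Indeed, the mean of this entropy is $mh(S)+o(m)$, by Proposition 4 with $s=\chi1_S$. It is also at most $I(g_1,\dots,g_m;x_S\mid k_0=k)+\mathrm{err}_m(k)$. By the chain rule and the mean ergodic theorem, this is at most $mh(S)+\mathrm{err}_m(k)$. These two statements give (9).

For a compactly supported probability measure $\theta$ on $Z$ and $k\in K$, define
$$e_m(\theta,k)=H([zy]_m\mid[zy]_0),\qquad z\sim\theta\text{ independent of }y=Y(k\xi).$$
This is concave in $\theta$ and at most $m\chi(S)+C$. It changes by $O(1)$ if $\theta$ is translated, or if $z$ is perturbed by an amount bounded in $|\cdot|_m$. By concavity and (9),
$$e_m(\theta,k)\ge mh-\mathrm{err}_m(k). \tag{10}$$

Round $\log a_t$ to a fixed lattice, obtaining $\bar a_t\in A$. Put $X_t(x)=(\bar a_t,[x]_{s(\bar a_t)})$. Given $\bar a_{t+m}$, there are $O(m^d)$ possibilities for $\bar a_t$. By Lemma 3, $X_{t+m}(x)$ therefore determines $X_t(x)$ up to
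$$C\log(2m)+C\,\mathbb E\|\log a_{t+m}-\log a_t-m\lambda\|. \tag{11}$$
When $k_0\sim\rho$, this is $o(m)$ uniformly in $t$.

**Lemma 6.** *Let $\ell\ge m$, and put $\theta_j=\mathrm{Ad}(a_{jm}^{-1})\theta$. With sums over $0\le j<\lfloor\ell/m\rfloor$ and expectations conditional on $k_0=k$,*
$$e_\ell(\theta,k)\ge\sum_j\mathbb E_k\,e_m(\theta_j,k_{jm})-\mathcal E(k),$$
$$H_\theta([z]_\ell\mid[z]_0)\le\sum_j\mathbb E_k\,H_{\theta_j}([z]_{2m}\mid[z]_m)+\mathcal E(k).$$
*Here $\mathcal E\geq0$ does not depend on $\theta$, and $\int\mathcal E\,d\rho\le\varepsilon_m\ell+Cm$ with $\varepsilon_m\to0$.*

*Proof.* Put $X^j=X_{jm}(zy)$ and $n=\lfloor\ell/m\rfloor$. Then
$$H(X^n\mid X^0)\ge H(X^n)-H(X^0)=\sum_j\bigl(H(X^{j+1}\mid X^j)-H(X^j\mid X^{j+1})\bigr).$$
The subtracted terms are bounded by (11). In the other terms, condition on $\mathcal A_{jm}$ and change variables by (2). This gives at least $\mathbb E_ke_m(\theta_j,k_{jm})$, with an error of the form (11). Replacing $X^n$ by $[zy]_\ell$ costs at most the sum of such errors plus $Cm$.

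For the second inequality, fix the walk and apply the chain rule to $z$ along the scales $s(a_{jm})+m\chi$. The errors have the same form. ∎

**Lemma 7.** *If $\theta$ is uniform on a unit segment in $Z$, then $e_m(\theta,k)\ge m(h+\delta)-\mathrm{err}_m(k)$, with an error independent of the segment.*

*Proof.* First let the segment be $[0,1]e_\beta$. Up to $O(1)$, $[zy]_m$ determines the cell of $y$ for the lower set $S\setminus\{\beta\}$. Given $y$, it has entropy at least $m\chi_\beta-C$. So (9) gives the claim.

By perturbation and concavity, the same bound holds for segments of length at least $m$ whose direction is within $e^{-m\chi_+}$ of a coordinate axis.

Now start with any unit segment. For fixed $m$ and $k$, (F2) shows that $\theta_j$ is of the preceding kind with probability tending to $1$ as $j\to\infty$, uniformly in the segment. Apply Lemma 6, let $\ell\to\infty$, and then let $m\to\infty$. This proves the claim for $e_\ell$. ∎

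**Proposition 8.** *For every $c>0$ there is $c'>0$ such that the following holds for large $\ell$. If $(\theta,k)$ is a random pair with $k\sim\rho$, then*
$$\mathbb E\,H_\theta([z]_\ell\mid[z]_0)\ge c\ell\quad\Longrightarrow\quad\mathbb E\,e_\ell(\theta,k)\ge(h+c')\ell .$$

*Proof.* By conditioning on $[z]_0$, we may assume that the support of $\theta$ has bounded diameter. Run an independent walk from $k$, and fix a large $m$. Call $j$ *active* if
$$H_{\theta_j}([z]_{2m}\mid[z]_m)\ge cm/2 .$$
By Lemma 6, for large $\ell$ the expected number of active $j$ is at least $c_1\ell/m$, where $c_1>0$ does not depend on $m$.

*Claim.* There is $q=q(m,c)$ such that every active $j$ satisfies
$$e_m(\theta_j^{*q},k')\ge m(h+\delta)-\mathrm{err}_m(k')\qquad(k'\in K).$$

The $m$-cells in which the conditional entropy is at least $cm/4$ have $\theta_j$-mass bounded below. Each meets at most $Ce^{m\chi(S)}$ of the $2m$-cells. In such an $m$-cell take the heaviest $2m$-cell. Only $O(1)$ cells come within $|\cdot|_{2m}$-distance $1$ of it. Since the entropy is large, some cell outside these has conditional mass bounded below in terms of $m$ and $c$.

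Pair these two cells. It follows that a part of $\theta_j$, of mass $\eta(m,c)>0$, is a mixture of uniform two-point measures whose differences lie in the compact set
$$\{v\in Z:|v|_m\le C,\ |v|_{2m}\ge1\}.$$

Choose $r$ large in terms of $m$, and cover this set by balls of radius $e^{-m\chi_+}/r$ centred in it. Let $q$ be large. With probability at least $1-1/m$, some $r$ of the $q$ summands come from two-point measures with differences in one ball, say with centre $v$.

Condition on everything except these $r$ fair choices. Up to a translation and an error bounded in $|\cdot|_m$, the sum is $bv$, where $b$ is binomial with parameters $(r,1/2)$. For large $r$, all but $1/m$ of the law of $b$ is a mixture of uniform measures on integer intervals of length at least $m/\|v\|$. Adding a uniform point of $[0,1]v$ changes $e_m$ by $O(1)$. The result is, up to mass $O(1/m)$, a mixture of uniform measures on unit segments. Lemma 7 proves the claim.

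Apply Lemma 6 to $\theta^{*q}$. Use the claim for active $j$ and (10) for the others. If $m$ was chosen large enough, then for large $\ell$,
$$\mathbb E\,e_\ell(\theta^{*q},k)\ge(h+c_1\delta/2)\ell .$$

We finish with the Kaimanovich–Vershik inequality. Let $z_1,z_2,\dots\sim\theta$, and let $u$ be uniform on $Q_{\ell\chi}$, all independent. For any independent $x$, the differential entropy of $xu$ is $H([x]_\ell)+\log\operatorname{vol}Q_{\ell\chi}+O(1)$. Its increment from $x=z_2\cdots z_iy$ to $x=z_1\cdots z_iy$ is $I(z_1;z_1\cdots z_iyu)$. By centrality and data processing, this is nonincreasing in $i$. Hence
$$\mathbb E\,e_\ell(\theta^{*q},k)-\ell h\le q\bigl(\mathbb E\,e_\ell(\theta,k)-\ell h\bigr)+o(\ell).$$
Take $c'=c_1\delta/4q$. ∎

## 6. No entropy at exponentially small scales

Put $D_t=X_t(n_t)$. By (2) it is equivalent to $X_t(y)$ up to $O(1)$, so
$$H(D_t\mid k_0)=th(S)+o(t). \tag{12}$$
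This holds for every lower set.

Choose a $D_t$-measurable element $p_t=\bar n_t\bar a_t$, where $\bar n_t\in N$ represents the cell. We can write
$$k_0B_t\in U_S\,p_t\gamma_t,$$
where $\gamma_t$ is a function of $(k_0,B_t)$, lies in a fixed compact set $\Omega\subset G$, and has $K$-component $k_t$.

**Proposition 9.** *If $S$ is unsaturated and $\zeta\sim\nu$ is an independent flag, then*
$$\sup_tH([Y(\gamma_t\zeta)]_L\mid k_0,D_t,\zeta)=o(L).$$

We first show that nearby elements of $\Omega$ differ, to leading order, by a central translation. Below, $\lesssim$ means inequality up to a random factor that stays tight as $L\to\infty$.

For random $\gamma,\gamma'\in\Omega$ put
$$\Psi(\zeta)=Y(\gamma'\zeta)^{-1}Y(\gamma\zeta).$$
Call a random flag $\zeta$ *regular* if $Y(\gamma\zeta)$ and $Y(\gamma'\zeta)$ are tight in $N$. This holds if $\zeta\sim\nu$ is independent of each of $\gamma,\gamma'$ separately.

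**Lemma 10.** *There is $r\geq d+1$ with the following property. Suppose $\zeta_1,\dots,\zeta_r$ are independent regular flags of law $\nu$ with $|\Psi(\zeta_i)|_T\lesssim1$. Then for all regular $\zeta,\zeta'$ and $\alpha\in S$:*

(a) $|\Psi_\alpha(\zeta)|\lesssim e^{-T\chi_\alpha}$ *and* $|\Psi_\alpha(\zeta)-\Psi_\alpha(\zeta')|\lesssim e^{-T\chi_\alpha}\operatorname{dist}(\zeta,\zeta')$;

(b) $|\Psi_\alpha(\zeta)|\lesssim e^{-T(\chi_\alpha+\chi_-)}$ *if* $\alpha\notin S_{\max}$.

*Proof.* Each $\Psi_\alpha$ is a quotient $P_\alpha/P$ of polynomials on $\mathcal F$ of bounded degree. Here $P$ is a product of squares of leading principal minors. It is bounded, and $P\gtrsim1$ at regular flags.

Take $r$ at least the dimension of the space of polynomials of this degree. By (1), evaluation at $\zeta_1,\dots,\zeta_r$ is almost surely injective on that space. So $\|P_\alpha\|_\infty\lesssim e^{-T\chi_\alpha}$, which gives (a). The first bound in (a) then also holds for $\Psi^{-1}$.

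For (b), note that column $i$ of $Y(\cdot)$ depends only on the $i$-dimensional subspace of the flag. Row $j$ of $Y(\cdot)^{-1}$ depends only on the $(j-1)$-dimensional subspace. Let $\alpha=(i,j)$ be non-maximal, so that $(i,j+1)$ or $(i-1,j)$ lies in $S$. Write $E_{ab}$ for the matrix units.

If $(i,j+1)\in S$, define $\zeta'$ by $Y(\gamma'\zeta')=Y(\gamma'\zeta)(1+\epsilon E_{j+1,j})$. Choose the random number $\epsilon\gtrsim1$ small enough that $\zeta'$ is regular. Only the $j$-dimensional subspace has moved, so
$$\Psi_{(i,j+1)}(\zeta')=\Psi_{(i,j+1)}(\zeta)-\epsilon\Psi_\alpha(\zeta).$$
Now (a) gives the required bound for $\Psi_\alpha$.

If $(i-1,j)\in S$, use $1+\epsilon E_{i,i-1}$ instead. The entry $(\Psi^{-1})_{(i-1,j)}$ changes by $\epsilon(\Psi^{-1})_\alpha$. This gives the required bound for $(\Psi^{-1})_\alpha$.

Finally,
$$\Psi_\alpha+(\Psi^{-1})_\alpha=-\sum_{i<l<j}\Psi_{(l,j)}(\Psi^{-1})_{(i,l)} .$$
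By induction on $j-i$, the bound holds for both $\Psi_\alpha$ and $(\Psi^{-1})_\alpha$. ∎

*Proof of Proposition 9.*

**Step 1: an upper bound uniform in $t$.** Put $\psi_t=H(X_{t+L}(y)\mid X_t(y),k_0)$. By (11), (12) and telescoping, the averages of $\psi_0,\psi_L,\psi_{2L},\dots$ have upper limit at most $Lh+o(L)$. Conditioning on $\mathcal A_j$ and using stationarity gives $\psi_{t+j}\ge\psi_t-C$ for all $j\geq0$. Hence $\sup_t\psi_t\le Lh+o(L)$.

Now let $t=t(L)$ be arbitrary, and put $\gamma=\gamma_t$. Take independent flags $\zeta_1,\dots,\zeta_r$ of law $\nu$, and put $\mathcal G=\sigma(k_0,D_t,\zeta_1,\dots,\zeta_r)$. For the rest of this proof, $(g_i)$, $B_T$ and $\xi$ refer to a fresh independent walk. Put $Y=Y(\gamma\xi)$.

After a change of variables, the bound on $\psi_t$ gives
$$H([Y]_L\mid\mathcal G)\le Lh+o(L).$$
For $0\le T\le T'\le L$, conditioning on $\gamma,g_1,\dots,g_T$ gives
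$$H([Y]_{T'}\mid[Y]_T,\mathcal G)\ge(T'-T)h-o(L).$$
Subtracting these lower bounds for $[0,T]$ and $[T+\ell,L]$, we obtain
$$H([Y]_{T+\ell}\mid[Y]_T,\mathcal G)\le\ell h+o(L)\qquad(T+\ell\le L). \tag{13}$$

**Step 2: one window.** Put $R_T=([Y(\gamma\zeta_i)]_T)_{i\le r}$. Let $T$ and $\ell$ be comparable to $L$, with $T+\ell\le L$ and $\ell\chi_+\le T\chi_-/2$. We show that
$$H(R_{T+\ell}\mid R_T,\mathcal G)=o(L). \tag{14}$$

Resample $\gamma'$ from the law of $\gamma$ given $(\mathcal G,R_T)$. Lemma 10 applies to this pair. Put $\tilde\xi=B_T\xi'$, where $\xi'\sim\nu$ is independent. By (2) and (F2), $\operatorname{dist}(\xi,\tilde\xi)\lesssim e^{-T\chi_-/2}$.

Let $z\in Z$ have entries $\Psi_\beta(\tilde\xi)$, $\beta\in S_{\max}$. If $|z|_T>L$, an event of probability $o(1)$, replace $z$ by the identity. Parts (a) and (b) of Lemma 10 give
$$Y=z\,Y(\gamma'\xi)\,u,\qquad|u|_{T+\ell}\lesssim1. \tag{15}$$

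Let $\mathcal G'$ be generated by $\mathcal G,R_T,\gamma',g_1,\dots,g_T,\xi'$. The pair $(\mathcal G',z)$ is independent of $\xi_T$. Write $\gamma'B_T=n'a'k'$. Then $k'\sim\rho$, and $\log a'=T\lambda+o(L)$ in $L^1$.

Let $\theta$ be the conditional law of $a'^{-1}za'$ given $\mathcal G'$. By change of variables, (15) and (13),
$$\mathbb E\,e_\ell(\theta,k')=H([Y]_{T+\ell}\mid[Y]_T,\mathcal G')+o(L)\le\ell h+o(L).$$
Proposition 8 now forces $H([z]_{T+\ell}\mid[z]_T,\mathcal G')=o(L)$. Also $H([z]_T)=O(\log L)$. So (15) gives $H([Y]_{T+\ell}\mid\mathcal G',\xi)=o(L)$. Given $(\mathcal G,R_T,\xi)$, the other data in $\mathcal G'$ are independent of $\gamma$. Therefore
$$H([Y(\gamma\xi)]_{T+\ell}\mid\mathcal G,R_T,\xi)=o(L).$$

Apply this to $r$ independent copies $\xi^1,\dots,\xi^r$ of $\xi$. Given $\mathcal G$ and these flags, the cells $[Y(\gamma\xi^i)]_{T+\ell}$ determine $R_{T+\ell}$ up to $o(L)$. To see this, resample $\gamma$ given these data, and apply Lemma 10(a) at level $T+\ell$ with the $\xi^i$ as interpolation points. The new flags are independent of $(\gamma,\mathcal G)$, so (14) follows.

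**Step 3: summing.** For $\tau>0$, divide $[\tau L,L]$ into a bounded number of such windows. This gives $H(R_L\mid\mathcal G)\le C\tau L+o(L)$. Since $\tau$ and $t(L)$ were arbitrary, the proposition follows. ∎

Put $h_0=\limsup H(\langle B_t\rangle_0)/t$. For $S=\Phi$, the pair $(k_0,\langle B_t\rangle_0)$ determines $D_t$ up to $O(1)$. So (12) gives $h(\Phi)\le h_0$.

**Corollary 11.** (i) *If $S$ is unsaturated, then $h_0\le h(S)$.*

(ii) *If $\Phi$ is unsaturated, then $\sup_tH(\langle B_t\rangle_L\mid\langle B_t\rangle_0)=o(L)$.*

*Proof.* (i) Choose a simple root $\alpha=(i,i+1)\in S$. Then $Y(g\xi_*)_\alpha=M'(g)/M(g)$. Here $M$ is the leading $i\times i$ minor, and $M'$ is that minor with row $i$ replaced by row $i+1$. For $B,B'\in G$ and $k,l\in K$ put
$$F(k,l)=M'(kBl)M(kB'l)-M'(kB'l)M(kBl).$$

If $B'\ne\pm B$, then $F\not\equiv0$. Indeed, choose $l$ so that the first $i$ columns of $Bl$ and $B'l$ span different subspaces $V,V'$. Choose a complement $E$ of $V'$ that meets $V$ in a line. Choose $k$ with
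$$kE=\operatorname{span}(e_{i+1},\dots,e_d),\qquad k^{-1}e_{i+1}\in V,\qquad k^{-1}e_i\perp V+E .$$
Then $M(kBl)=0$, while $M'(kBl)$ and $M(kB'l)$ are nonzero.

Consider the minimum of $\|F\|_\infty$ over pairs with $\|B\|,\|B'\|\le R$ and $\|B^{-1}B'\pm1\|\ge1$ for both signs. It is a positive semialgebraic function of $R$, so it is at least $R^{-C}$ for large $R$.

The function $F^2$ is a polynomial in the flags $k^{\mathsf T}\xi_*$ and $l\xi_*$. The flag $k_0^{\mathsf T}\xi_*$ has the stationary law of the transposed walk. Apply (1) in each variable, and take a union bound over the exponentially many pairs in $\operatorname{supp}\mu^{*t}$. For a suitable $C_1$, with probability tending to $1$, all pairs in this support with $\|B^{-1}B'\pm1\|\ge1$ satisfy
$$|Y(k_0B\zeta)_\alpha-Y(k_0B'\zeta)_\alpha|\ge e^{-C_1t}.$$

The data $k_0,\zeta,D_t,[Y(\gamma_t\zeta)]_L$ determine $Y(k_0B_t\zeta)_\alpha$ to within $e^{Ct-L\chi_\alpha}$. Take $L=C_2t$ with $C_2$ large. These data then determine $\langle B_t\rangle_0$ up to $o(t)$. By Proposition 9 and (12), $H(\langle B_t\rangle_0)\le th(S)+o(t)$.

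(ii) Now $k_0B_t=p_t\gamma_t$. The lines of $d+1$ independent flags $\zeta_i\sim\nu$ almost surely form a projective basis. A projective transformation depends smoothly on the images of such a basis. So the flags and the cells $[Y(\gamma_t\zeta_i)]_L$ determine $\pm\gamma_t$ with error $\lesssim e^{-L\chi_-}$.

By Proposition 9 and left invariance, $H(\langle B_t\rangle_{L\chi_-}\mid k_0,D_t)=o(L)$ uniformly in $t$. Finally, $(k_0,\langle B_t\rangle_0)$ determines $D_t$ up to $O(1)$, and $k_0$ is independent of $B_t$. ∎

## 7. No entropy at smaller scales

The following theorem replaces the separation hypothesis. Its proof is independent of §§3–6.

**Theorem 12.** *If $\sup_tH(\langle B_t\rangle_L\mid\langle B_t\rangle_0)=o(L)$, then $h_\mu=h_0$.*

We need one anti-concentration estimate. There are $C_0,\eta>0$ such that, for large $m$ and $w\sim\mu^{*m}$,
$$\mathbb P\bigl(|\varphi(\mathrm{Ad}(w^{-1})X)-x|\le e^{-C_0m}\bigr)\le e^{-2\eta m} \tag{16}$$
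for all unit $X\in\mathfrak{sl}_d$, unit functionals $\varphi$, and $x\in\mathbb R$.

To prove this, split $w=w_1w_2$ into halves, and let $w_1'$ be an independent copy of $w_1$. Put $X'=\mathrm{Ad}(w_1^{-1})X-\mathrm{Ad}(w_1'^{-1})X$. By Cauchy–Schwarz, the square of the probability in (16) is at most
$$\mathbb P\bigl(|\varphi(\mathrm{Ad}(w_2^{-1})X')|\le2e^{-C_0m}\bigr).$$
Apply (F3) to $w_1$, with a functional vanishing on $\mathrm{Ad}(w_1'^{-1})X$. This shows that $\|X'\|\ge e^{-Cm}$ outside an exponentially small event. Applying (F3) to $w_2$ gives (16).

*Proof of Theorem 12.* Clearly $h_0\le h_\mu$. Fix an integer $b\ge1$ such that, for all $m$, the set $\Sigma=\operatorname{supp}\mu^{*m}$ has at most $e^{bm}$ elements and $\|\mathrm{Ad}\,g^{\pm1}\|\le e^{bm}$ on $\Sigma$. Let $m$ be large.

Join two points of $\Sigma$ if their distance is at most $e^{-\ell}$. Let $\mathcal C_\ell$ be the partition into connected components. These partitions are nested. Each component has diameter at most $e^{bm-\ell}$, and different components are more than $e^{-\ell}$ apart.

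Let $F(\ell)$ be the entropy of $\mathcal C_\ell$ for $\mu^{*m}$. Then $F(\infty)=H(\mu^{*m})\ge mh_\mu$. The hypothesis gives
$$F(4bm)\le H(\langle B_m\rangle_{4bm})\le mh_0+o(m).$$
It therefore suffices to prove
$$F(\infty)-F(4bm)=o(m). \tag{17}$$

**Step 1: a reference walk and a perturbation of it.** Let $\tilde x_j,w_j$ ($j\ge0$) be independent with law $\mu^{*m}$. Let $\mathcal R_j$ be generated by those with index less than $j$, and let $\mathcal R=\mathcal R_\infty$. Put
$$\tilde W_0=1,\qquad\tilde W_{j+1}=\tilde x_jw_j\tilde W_j,\qquad\ell_j=\lceil\log\|\mathrm{Ad}\,\tilde W_j^{-1}\|\rceil+4bm .$$
Call $j$ a *record* if $\ell_j>\ell_i$ for all $i<j$. We have $\ell_0=4bm$, $\ell_{j+1}\le\ell_j+2bm$, and $\ell_j\to\infty$. Hence, almost surely,
$$\sum_{j\text{ record}}\bigl(F(\ell_j+2bm)-F(\ell_j)\bigr)\ge F(\infty)-F(4bm). \tag{18}$$

Given $\mathcal R$, choose $x_0,x_1,\dots$ independently as follows. At a record, sample $x_j$ from $\mu^{*m}$ conditioned on the component $\mathcal C_{\ell_j}(\tilde x_j)$. Otherwise put $x_j=\tilde x_j$. Define
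$$W_0=1,\qquad W_{j+1}=x_jw_jW_j .$$
Since $\ell_j$ is $\mathcal R_j$-measurable, the $x_j,w_j$ are unconditionally independent with law $\mu^{*m}$. So $W_j$ has the law of $B_{2mj}$. Its conditional law given $\mathcal R$ depends only on $\mathcal R_j$.

**Step 2: the two walks stay close.** Right multiplication by $g$ is $\|\mathrm{Ad}\,g^{-1}\|$-Lipschitz. Thus $\mathbb E[\operatorname{dist}(W_j,\tilde W_j)\mid\mathcal R]\le\Delta_j$, where
$$\Delta_j=\sum_{i<j}e^{\ell_i-3bm}\,\mathbb E[\operatorname{dist}(x_i,\tilde x_i)\mid\mathcal R]$$
is nondecreasing and $\mathcal R_j$-measurable.

Let $i$ be a record and $\ell\ge\ell_i$. Given $\mathcal R_i$, the probability that $x_i,\tilde x_i$ share a component of $\mathcal C_\ell$ but not of $\mathcal C_{\ell+1}$ is at most $F(\ell+1)-F(\ell)$. This follows from $1-p\le-\log p$. The record values are distinct integers, so
$$\mathbb E\Delta_\infty\le e^{-2bm}\sum_{n\ge0}\sum_{\ell\ge n}e^{n-\ell}\bigl(F(\ell+1)-F(\ell)\bigr)\le2bm\,e^{-2bm}. \tag{19}$$

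**Step 3: the perturbation carries little information.** Put $L=(C_0+7b)m$. Let $u$ be independent and Haar-uniform on the ball of radius $e^{-L}$ about $1$.

Let $I_j$ be the mutual information of $W_j$ and $W_ju$ under the conditional law given $\mathcal R$. It is $\mathcal R_j$-measurable. Up to $O(1)$, it equals the entropy of $\langle W_j\rangle_L$ under that law. The chain rule gives the exact identity
$$I_{j+1}-I_j=I(x_j;\,x_jw_jW_ju)\ge0, \tag{20}$$
with the right side also computed under that law.

Balls in $G$ grow at most exponentially, so (19) gives $H(\langle W_j\rangle_0\mid\mathcal R)=O(1)$. By the hypothesis and monotone convergence,
$$\mathbb E I_\infty\le\sup_jH(\langle W_j\rangle_L\mid\langle W_j\rangle_0)+O(1)=o(m). \tag{21}$$
Consequently the $\mathcal R_j$-measurable events
$$\mathcal B_j=\{I_j\le\eta m/40,\ \Delta_j\le1/20\}$$
satisfy $\mathbb P(\bigcap_j\mathcal B_j)\to1$ as $m\to\infty$.

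**Step 4: each block is detected.** We claim that there is $c>0$, independent of $m$ and $j$, such that on $\mathcal B_j\cap\{j\text{ is a record}\}$,
$$\mathbb E[I_{j+1}-I_j\mid\mathcal R_j]\ge c\bigl(F(\ell_j+2bm)-F(\ell_j)\bigr). \tag{22}$$
It is essential that (22) has no additive error.

Fix such a value of $\mathcal R_j$. Put $\tilde W=\tilde W_j$ and $V=\tilde W^{-1}W_ju$. Apply Markov's inequality to the information function of $\langle W_j\rangle_L$ and to $\operatorname{dist}(W_j,\tilde W)$. We obtain a set $E$ with $\mathbb P(V\in E)\ge0.9$, which lies in a fixed compact set and is a union of at most $e^{\eta m}$ balls of radius $2e^{-L}$.

Fix also the component $\mathcal C=\mathcal C_{\ell_j}(\tilde x_j)$. The variables $x_j$, $w=w_j$ and $V$ are now independent. By (20), the average increment is $I(x_j;O)$, where
$$O=(w,\;x_jw\tilde WV).$$
Let $P_x$ be the law of $O$ given $x_j=x$, and let $P$ be its unconditioned law. Let $p(x)$ be the conditional mass of $\mathcal C_{\ell_j+2bm}(x)$ in $\mathcal C$. Define the test
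$$T_x=\{(w,o):(xw\tilde W)^{-1}o\in E\}.$$
Then $P_x(T_x)\ge0.9$.

Suppose $x'\in\mathcal C$ lies outside $\mathcal C_{\ell_j+2bm}(x)$. Write $x^{-1}x'=\exp X$, where
$$e^{-\ell_j-2bm}\le\|X\|\le2e^{bm-\ell_j}.$$
Under $P_{x'}$, the test succeeds exactly when $\exp(X_w)V\in E$, where $X_w=\mathrm{Ad}(\tilde W^{-1}w^{-1})X$. We have $\|X_w\|\le2e^{-2bm}$, so success is possible only for $V$ in a fixed compact set. For each such $V$, it confines $X_w$ to at most $e^{\eta m}$ balls of radius $Ce^{-L}$.

Choose a unit functional $\varphi_0$ with $\|\varphi_0\circ\mathrm{Ad}\,\tilde W^{-1}\|=\|\mathrm{Ad}\,\tilde W^{-1}\|$. We have $\|\mathrm{Ad}\,\tilde W^{-1}\|\|X\|\ge e^{-6bm-1}$. Apply (16) to $\varphi_0(X_w)$, once for each ball. Since $w$ is independent of $V$, we get $P_{x'}(T_x)\le e^{-\eta m}$. Hence
$$P(T_x)\le p(x)+e^{-\eta m}.$$

If $p(x)\le1/2$, data processing for relative entropy gives, for large $m$,
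$$D(P_x\|P)\ge0.9\log\frac1{p(x)+e^{-\eta m}}-0.33\ge\frac13\log\frac1{p(x)+e^{-\eta m}}\ge c_1\log\frac1{p(x)} .$$
Here $0.33$ bounds the binary entropy of a probability that is at least $0.9$. The last inequality uses $p(x)\ge e^{-Cm}$, which holds because $\mu$ is finitely supported.

At most one subcomponent has mass $p>1/2$. Its entropy term satisfies $p\log(1/p)\le1-p$, which is at most $1/\log2$ times the sum of the other terms. Thus $I(x_j;O)=\mathbb E\,D(P_{x_j}\|P)$ is at least a constant times the entropy of $\mathcal C_{\ell_j+2bm}$ within $\mathcal C$. Averaging over $\mathcal C$ proves (22).

**Step 5: summing.** By (18), (20) and (22),
$$\mathbb E I_\infty\ge c\,\mathbb P\Bigl(\bigcap_j\mathcal B_j\Bigr)\bigl(F(\infty)-F(4bm)\bigr).$$
Together with (21), this proves (17). ∎

## 8. Proof of Theorem 2

We know that $h(S)\le\min\{h_\mu,\chi(S)\}$ for every admissible $S$. If no set is deficient, we are done.

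Otherwise, Proposition 5 gives a deficient lower set of entropy $h_*$. Choose one, $S$, that is minimal under inclusion. For $\beta\in S_{\max}$ the lower set $S\setminus\{\beta\}$ is not deficient, so
$$h(S\setminus\{\beta\})+\chi_\beta=\chi(S)>h(S).$$
Thus $S$ is unsaturated. Corollary 11(i) gives
$$h(\Phi)\le h_0\le h(S)\le h(\Phi),$$
so all these numbers equal $h_*$.

The set $\Phi$ is also unsaturated. This is already known if $S=\Phi$. If $S\ne\Phi$, then $S$ omits the unique maximal root $(1,d)$. In that case $h(\Phi\setminus\{(1,d)\})=h(\Phi)$, which gives the claim.

Corollary 11(ii) and Theorem 12 now give $h_\mu=h_0=h_*$. Hence every deficient set has entropy $h_\mu$. This proves Theorem 2, and with it Theorem 1. ∎
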